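\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\epsilon\varepsilon
\let\phi\varphi
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dif}{\mathop{}\!\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
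\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Reconstruction from Weyl's law]{A reconstruction theorem for spectral triples satisfying Weyl's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Weyl's law characterises manifolds. Consider a commutative spectral triple of finite uniform multiplicity that satisfies the order one condition and whose spectral distance metrises its spectrum. Suppose that it obeys the local Weyl law of some real dimension \(p\) relative to a measure whose small balls are no larger than Euclidean balls, in both cases up to a power remainder. Then \(p\) is an integer, the spectrum is a closed smooth manifold with a H\"older Riemannian metric, and the operator is of Dirac type on a continuous Clifford module. No regularity, finiteness, or orientability is assumed, and the topological conclusion survives small fixed errors in the hypotheses. The mechanism is a sharp inequality: Weyl's constant is the least possible, and is attained only in integer dimensions. We deduce a reconstruction theorem for Connes--Landi deformations without smoothness axioms, as well as an exact characterisation of H\"older Riemannian manifolds amongst Dirichlet spaces.
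\end{abstract}

\maketitle

\section{Introduction}

In the same way that the dimension and volume of a closed Riemannian manifold can be read off from the eigenvalues of a Dirac-type operator, its Riemannian measure can be read off from the spectral projections. The first fact is Weyl's law and the second is the \emph{local Weyl law}~\cite{Ho}; together, they underlie the theory of integration on spectral triples. Recognising that a spectral triple comes from a manifold at all has required information of a different kind. Connes's reconstruction theorem~\cite{Con13}, which followed an attempt by Rennie and V\'arilly~\cite{RV}, assumes that all iterated commutators of \(\abs{D}\) with the algebra are bounded, that \(\cap_k \Dom D^k\) is a finitely generated projective module, and that a Hochschild cycle, which supplies the candidate coordinates, is given. The extensions by \'Ca\'ci\'c to almost-commutative spectral triples~\cite{Ca12} and to Connes--Landi deformations~\cite{Ca15,CL} reduce to Connes's theorem, and so inherit these axioms. In all these results, infinite differentiability is part of the hypothesis.

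Some substitute for these axioms is certainly needed. By theorems of Sullivan~\cite{Su79} and Teleman~\cite{Te}, every closed oriented topological manifold of dimension other than four carries a signature operator, whether or not it is smoothable. Sullivan has suggested that smoothability should nonetheless be visible in the analysis of Dirac operators~\cite{Su99}.

In this paper, we show that Weyl's law itself can replace the regularity, finiteness, and orientability axioms. The integrality of the dimension, the differentiable structure, the vector bundle, and the Clifford relations all become conclusions. The reason is that the classical constant in Weyl's law is extremal: for a given volume and speed of propagation, no space has asymptotically fewer states than Euclidean space, and equality is rigid.

We begin in \S\ref{sec:speed} with the consequences of the order one condition. For us, a \emph{spectral triple} \((\cA,H,D)\) consists of a self-adjoint operator \(D\) with compact resolvent on \(H\) and a unital \(\ast\)-algebra \(\cA \subset B(H)\) whose elements preserve \(\Dom D\) and have bounded commutators with \(D\). Balls \(B(x,r)\) are closed, and for real \(p>0\), we set
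\[
	\omega \coloneqq \frac{\pi^{p/2}}{\Gamma(1+p/2)}, \qquad w \coloneqq (2\pi)^{-p}\omega.
\]

\begin{definition}\label{def:weyl}
Let \((\cA,H,D)\) be a spectral triple with \(\cA\) commutative, and let \(C(X)\) be the norm closure of \(\cA\). We call it a \emph{first-order triple} of multiplicity \(m\) if the following hold.
\begin{enumerate}
	\item \emph{Order one}: \([[D,a],b]=0\) for all \(a,b \in \cA\).
	\item \emph{Metric}: The distance \(d(x,y) \coloneqq \sup\{a(x)-a(y) : a = a^\ast \in \cA,\ \norm{[D,a]} \leq 1\}\) is finite and induces the topology of \(X\).
	\item \emph{Multiplicity}: \(H = L^2(X,\mu;\bC^m)\) as a \(C(X)\)-module, for a given finite Borel measure \(\mu\).
\end{enumerate}
Let \(P_\lambda \coloneqq 1_{[0,\lambda]}(\abs{D})\). For real \(p,\epsilon,R>0\), we call such a triple \emph{\((\epsilon,R)\)-Weyl} of dimension \(p\) if, in addition:
\begin{enumerate}
	\item[(W)] For all \(\lambda \geq 1/R\) and all positive \(T \in \cA' = L^\infty(X,\mu;M_m(\bC))\),
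	\[
		\abs*{\Tr(TP_\lambda) - w\lambda^p \int \tr T \dif\mu} \leq \epsilon w \lambda^p \int \tr T \dif\mu.
	\]
	\item[(V)] For all \(x \in X\) and \(r \leq R\), we have \(\mu(B(x,r)) \leq (1+\epsilon)\omega r^p\).
\end{enumerate}
We call it \emph{Weyl} if, for some \(C_0,\alpha>0\), it is \((C_0R^\alpha,R)\)-Weyl for all small \(R\).
\end{definition}

Each of (W) and (V) holds in non-Riemannian examples once \(\mu\) is suitably normalised; the content of the definition is that one measure serves for both. Every Dirac-type operator on a closed connected Riemannian manifold defines a Weyl triple.

Next, in \S\ref{sec:charts}, we prove two results in metric geometry, which produce coordinates from an approximate convolution identity for Gaussians. We first apply them in \S\ref{sec:extremal}, to a statement that involves only the eigenvalues and the Hausdorff measure \(\cH^p\), normalised by the gauge \(\omega(\operatorname{diam}/2)^p\).

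\begin{theorem}\label{thm:B}
Let \((\cA,H,D)\) be a first-order triple of multiplicity \(m\) with \(\mu = \cH^p\), and let \(N(\lambda) \coloneqq \Tr P_\lambda\). Then
\[
	\limsup_{\lambda \to \infty} \lambda^{-p}N(\lambda) \geq m w\, \cH^p(X).
\]
If Weyl's law \(N(\lambda) \sim m w\, \cH^p(X)\lambda^p\) holds, then \(p\) is an integer, and at small scales, \(X\) is close to \(\bR^p\) around most of its points.
\end{theorem}

The last clause is made precise in Theorem~\ref{thm:extremal}. Thus, in this setting, Berry's continuation of Weyl's formula to fractional dimensions~\cite{Be} is a lower bound that is never attained.

In \S\ref{sec:recon}, we come to our main result.

\begin{theorem}\label{thm:main}
Let \((\cA,H,D)\) be a first-order triple of multiplicity \(m\), and let \(p>0\) be real.
\begin{enumerate}
	\item There is \(\epsilon_0 = \epsilon_0(p,m)>0\) such that, if the triple is \((\epsilon_0,R)\)-Weyl of dimension \(p\) for some \(R\), then \(p\) is an integer and \(X\) is bi-H\"older homeomorphic to a closed smooth \(p\)-manifold.
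	\item Suppose that the triple is Weyl of dimension \(p\). Then, for some \(\beta>0\), the space \(X\) is a closed \(C^{1,\beta}\) manifold of dimension \(p\), and \(d\) and \(\mu\) are the distance and volume of a \(\beta\)-H\"older Riemannian metric \(g\). Moreover, \(H \cong L^2(X,S)\) for a Hermitian vector bundle \(S\), the eigenvectors of \(D\) are H\"older sections that span every fibre, and there is a continuous bundle map \(\cl : T^\ast X \to \End(S)\) such that
	\[
		\cl(\xi)^2 = -g(\xi,\xi), \qquad [D,f] = \cl(\dif f)
	\]
	for every \(\xi \in T^\ast X\) and every Lipschitz function \(f\), in particular for \(f \in \cA\).
\end{enumerate}
\end{theorem}

This theorem neither contains Connes's nor is contained in it. It assumes no differentiability, and in return it yields a metric that is H\"older rather than smooth.

Finally, in \S\ref{sec:appl}, we give two applications. Theorem~\ref{thm:CL} reconstructs Connes--Landi deformations without the regularity, finiteness, and orientability conditions of~\cite{Ca15}. Theorem~\ref{thm:dirichlet} states that a compact strongly local Dirichlet space is a Riemannian manifold with H\"older metric \emph{if and only if} it is Weyl; in particular, our hypotheses cannot yield more regularity in that setting.

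The closest earlier result known to us is that of Carron and Tewodrose~\cite{CT}: a Dirichlet space whose heat kernel is the Euclidean Gaussian in the distance, at all pairs of points, is Euclidean, and an approximate version holds. Our hypotheses concern only the diagonal of the spectral function, and our operators have no Markov property, so the Gaussian off the diagonal has to be derived. Bakry, Concordet, and Ledoux~\cite{BCL} obtain Euclidean rigidity from a sharp logarithmic Sobolev inequality on manifolds of non-negative Ricci curvature. In the forward direction, Weyl laws have been established for spaces with Ricci curvature bounded below~\cite{AHT} and studied for spectral triples~\cite{Po}.

We borrow several ideas. Finite propagation is used as in Cheeger--Gromov--Taylor~\cite{CGT}. The Cauchy--Schwarz argument behind our inequality is akin to Siegel's proof of Minkowski's theorem~\cite{Si}, and its case of equality is a continuous analogue of the spectral excess theorem of Fiol and Garriga for graphs~\cite{FG}. We pass from Gaussians to Hilbert space following Schoenberg~\cite{Sch}, and use second moments in the manner of Kowalski--Preiss~\cite{KP} and David--Kenig--Toro~\cite{DKT}. The passage from approximate charts to manifolds is Reifenberg's method, in the intrinsic form due to Cheeger and Colding~\cite{CC}.

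\section{Operators of unit speed}\label{sec:speed}

\subsection{Consequences of the order one condition}

The following facts are essentially known; finite propagation is due to Hilsum (see~\cite[\S 12.2]{Con13}). We include a proof, since we do not assume regularity.

\begin{lemma}\label{lem:order}
Let \((\cA,H,D)\) be a first-order triple.
\begin{enumerate}
	\item Every real \(1\)-Lipschitz function \(f\) preserves \(\Dom D\), and \([D,f]\) extends to an element of \(\cA'\) of norm at most \(1\).
	\item \((X,d)\) is a length space.
	\item \(1_U e^{itD} 1_V = 0\) for Borel sets \(U\), \(V\) with \(\dist(U,V)>\abs{t}\).
\end{enumerate}
\end{lemma}

\begin{proof}
For self-adjoint \(a_1,\dotsc,a_k \in \cA\), order one gives \([D,P(a)] = \sum_i \partial_iP(a)[D,a_i]\) for polynomials \(P\), and hence, by approximation, for \(P \in C^1(\bR^k)\). We may therefore adjoin all such \(P(a)\) to \(\cA\) without changing \(d\). Then \(\cA\) contains partitions of unity, and by the Leibniz rule, \([D,a]\) vanishes off the support of \(a\).

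Let \(\cL\) be the uniform closure of \(\{a=a^\ast \in \cA : \norm{[D,a]} \leq 1\}\). Its elements are \(1\)-Lipschitz and, by weak compactness, satisfy the conclusion of (1). The commutator of \(D\) with \(k^{-1}\log(e^{ka}+e^{kb})\) is a pointwise convex combination of \([D,a]\) and \([D,b]\), so that \(\cL = -\cL\) is a lattice. By the definition of \(d\), any real \(1\)-Lipschitz function can be approximated at any two points by elements of \(\cL\). The lattice form of the Stone--Weierstrass theorem now proves (1).

Next, suppose that \(f\) is only locally \(1\)-Lipschitz. Choose a finite open cover by sets \(U_i\) on which it is \(1\)-Lipschitz, and a subordinate partition of unity \(\chi_i \in \cA\). For any \(\delta>0\), there are self-adjoint \(a_i \in \cA\) with \(\norm{[D,a_i]} \leq 1\) and \(\abs{a_i-f}<\delta\) on \(U_i\). The operator
\[
	\Bigl[D,\sum\nolimits_i \chi_ia_i\Bigr] = \sum\nolimits_i \chi_i[D,a_i] + \sum\nolimits_i (a_i-f)[D,\chi_i]
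\]
has norm at most \(1+O(\delta)\), so that \(f \in \cL\). Applied to truncations of the distance along chains with steps shorter than a given length, this shows that every such chain distance equals \(d\). This proves (2).

Finally, let \(f \coloneqq \dist(\cdot,V)\) and \(s>0\). Since \([D,e^{2sf}] = 2se^{sf}[D,f]e^{sf}\), Gronwall's inequality gives \(\norm{e^{sf}e^{itD}\xi} \leq e^{s\abs{t}}\norm{e^{sf}\xi}\) for \(\xi \in \Dom D\), and hence for all \(\xi\). Take \(\xi = 1_V\xi\) and let \(s \to \infty\).
\end{proof}

Most of our arguments use only the following property of \(\abs{D}\).

\begin{definition}
Let \((X,d)\) be a compact metric space with a finite Borel measure \(\mu\) of full support. A self-adjoint operator \(\Lambda \geq 0\) with compact resolvent on \(H = L^2(X,\mu;\bC^m)\) has \emph{unit speed} if \(1_U\cos(t\Lambda)1_V=0\) whenever \(\dist(U,V)>\abs{t}\).
\end{definition}

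Fix an orthonormal basis of Borel eigenvectors \(\psi_j\) of \(\Lambda\) with eigenvalues \(\lambda_j\); when \(\Lambda = \abs{D}\), take them to be eigenvectors of \(D\). The conditions (W) and (V) make sense for \(\Lambda\), and (W) says that the matrix
\[
	e_\lambda(x) \coloneqq \sum_{\lambda_j \leq \lambda} \psi_j(x)\psi_j(x)^\ast
\]
lies between \((1-\epsilon)w\lambda^p\) and \((1+\epsilon)w\lambda^p\) for almost every \(x\) and all \(\lambda \geq 1/R\).

\subsection{An extremal Bessel function}

For real \(p>0\), let
\[
	F(s) \coloneqq \Gamma(1+p/2)\,(2/s)^{p/2}J_{p/2}(s), \qquad \gamma_t(r) \coloneqq (4\pi t)^{-p/2}e^{-r^2/4t}.
\]
For integral \(p\), the even entire function \(F\) is the Fourier transform of the normalised indicator function of the unit ball of \(\bR^p\). For all \(p>0\), classical formulae~\cite{Wa} give the following.
\begin{enumerate}
	\item[(F1)] \(F(s) = \int_{-1}^1 \cos(su)\dif\sigma(u)\), where \(\sigma\) is the probability measure proportional to \((1-u^2)^{(p-1)/2}\dif u\). Hence \(0 < 1-F(s) \leq s^2/(2p+4)\) for real \(s \neq 0\), with asymptotic equality on the right as \(s \to 0\).
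	\item[(F2)] \(\abs{F(s)}+\abs{F'(s)} \leq C(1+\abs{s})^{-(p+1)/2}\).
	\item[(F3)] \(\int_0^\infty F(s)^2 \dif(ws^p) = 1/\omega\).
	\item[(F4)] \(\int_0^\infty \omega r^p F(r\lambda)\abs{\gamma_t'(r)}\dif r = e^{-t\lambda^2}\).
\end{enumerate}
Indeed, (F1) is Poisson's integral, (F3) restates \(\int_0^\infty J_{p/2}(s)^2s^{-1}\dif s = 1/p\), and (F4) follows by integrating the power series of \(F\) term by term.

Suppose that \(\Lambda\) has unit speed and that its counting function is \(O(\lambda^p)\). By (F2), \(F(r\Lambda)\) is Hilbert--Schmidt, and by (F1), its kernel vanishes almost everywhere on \(\{d>r\}\). Moreover, if a non-decreasing function satisfies \(0 \leq n(\lambda) \leq K\lambda^p\) for \(\lambda \geq 1/r\), then (F2) and a dyadic decomposition give
\begin{equation}\label{eq:tail}
	\int_{\lambda>M/r} F(r\lambda)^2\dif n(\lambda) \leq CKM^{-1}r^{-p}, \qquad M \geq 1.
\end{equation}

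\section{Euclidean charts on metric spaces}\label{sec:charts}

\subsection{Charts from a Gaussian identity}

\begin{definition}
Let \(p\) be an integer. A \emph{\(\delta\)-chart} at \((x,r)\) on a metric space is a map \(\phi : B(x,r) \to \bR^p\) with \(\phi(x)=0\), such that \(\abs[\big]{\abs{\phi(y)-\phi(z)}-d(y,z)} \leq \delta r\) for all \(y\), \(z\), and such that every point of the Euclidean ball \(B(0,r)\) lies within \(\delta r\) of the image.
\end{definition}

Now let \(p>0\) be real, let \(X\) be a compact metric space with a finite Borel measure \(\mu\), and let \(R>0\). Define
\begin{gather*}
	k_t(x,y) \coloneqq \max\{\gamma_t(d(x,y))-\gamma_t(R),0\} = \int_0^R 1_{\{d(x,y) \leq r\}}\abs{\gamma_t'(r)}\dif r,\\
	I_t(x,y) \coloneqq \int k_t(x,z)k_t(y,z)\dif\mu(z).
\end{gather*}
If (V) holds with \(\epsilon \leq 1\), then \(\int k_t(x,z)\dif\mu(z) \leq 2\). In that case, \(k_t\) and \(I_t\) are bounded by \(Ct^{-p/2}\) and are \(Ct^{-(p+1)/2}\)-Lipschitz in each variable. To \emph{rescale by \(\ell\)} is to replace \((d,\mu,R,t)\) by \((d/\ell,\mu/\ell^p,R/\ell,t/\ell^2)\), which leaves \(t^{p/2}k_t\) and \(t^{p/2}I_t\) unchanged.

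\begin{proposition}\label{prop:flat}
For each \(p>0\), there are \(L_0,C,c>0\) with the following property. Let \(R \geq L \geq L_0\), let \(\delta \coloneqq L^{-p-10}\), and let \(Y \subset B(o,L)\) be a Borel set containing \(o\). Suppose that
\begin{enumerate}
	\item[(a)] \(\mu(B(x,r)) \leq (1+\delta)\omega r^p\) for all \(x \in X\) and \(r \leq R\);
	\item[(b)] \(\mu(Y \cap B(o,r)) \geq \omega r^p-\delta\) for all \(r \leq L\);
	\item[(c)] \(\abs{I_t(y,y')-\gamma_{2t}(d(y,y'))} \leq \delta t^{-p/2}\) for all \(y,y' \in Y\) and \(t \in \{1,L^7\}\).
\end{enumerate}
Then \(p\) is an integer, and the metric space \(Y\) has a \(CL^{-c}\)-chart at \((o,1/L)\).
\end{proposition}

\begin{proof}
All implied constants depend only on \(p\).

First, we map \(Y\) into a real Hilbert space. Let \(T \coloneqq L^7\) and
\[
	\Phi(y) \coloneqq \bigl(4T(8\pi T)^{p/2}\bigr)^{1/2}\bigl(k_T(y,\cdot)-k_T(o,\cdot)\bigr) \in L^2(X,\mu;\bR).
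\]
By (c), for \(y,y' \in Y\),
\begin{equation}\label{eq:hilbert}
	\abs{\Phi(y)-\Phi(y')}^2 = 8T\bigl(1-e^{-d(y,y')^2/8T}\bigr)+O(T\delta) = d(y,y')^2+O(L^{-3}).
\end{equation}

Next, we compute second moments. Let \(\nu \coloneqq \Phi_\ast(\mu|_Y)\) and
\[
	Z(q) \coloneqq (2\pi)^{-p/2}\int e^{-\abs{z-q}^2/2}\dif\nu(z), \qquad \Sigma \coloneqq (2\pi)^{-p/2}\int z \otimes z\, e^{-\abs{z}^2/2}\dif\nu(z).
\]
By (a) and (b), \(\mu(Y \cap B(o,r)) = \omega r^p+O(L^{-10})\) for \(r \leq L\), and \(\mu(B(o,L) \setminus Y) = O(L^{-10})\). Hence, by~\eqref{eq:hilbert}, the third derivative of \(Z\) is \(O(1)\) on the unit ball, and as \(L \to \infty\),
\begin{equation}\label{eq:trace}
	\Tr\Sigma = (2\pi)^{-p/2}\int_0^\infty r^2e^{-r^2/2}\dif(\omega r^p)+o(1) = p+o(1).
\end{equation}
Let \(y,y' \in Y_0 \coloneqq Y \cap B(o,1/L)\), and put \(h \coloneqq \Phi(y)-\Phi(y')\) and \(q \coloneqq \frac12(\Phi(y)+\Phi(y'))\); both are \(O(1/L)\). Up to \(O(L^{-3})\), we may restrict the integral defining \(I_1(y,y')\) to \(Y\) and replace \(k_1\) by \(\gamma_1 \circ d\). The parallelogram law and~\eqref{eq:hilbert} then give
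\[
	I_1(y,y') = (8\pi)^{-p/2}e^{-\abs{h}^2/8}Z(q)+O(L^{-3}).
\]
Thus \(Z(q) = 1+O(L^{-3})\) by (c). This includes the case \(y=y'\), so that Taylor's theorem yields
\[
	O(L^{-3}) = Z(\Phi(y))+Z(\Phi(y'))-2Z(q) = \tfrac14\ip{h}{(\Sigma-Z(0))h}+O(L^{-3}).
\]
Since \(\Phi(o)=0\), polarisation shows that the vectors \(v_y \coloneqq L\Phi(y)\), which have norm at most \(2\), satisfy
\begin{equation}\label{eq:cov}
	\ip{v_y}{\Sigma v_{y'}} = \ip{v_y}{v_{y'}}+O(1/L), \qquad y,y' \in Y_0.
\end{equation}

We can now determine the dimension. Let \(k \coloneqq \lfloor p \rfloor\) and \(\tau \coloneqq L^{-1/(4k+4)}\). We claim that all the \(v_y\) lie within \(\tau\) of a subspace of dimension at most \(k\). Otherwise, we could choose \(k+1\) of them, each at distance more than \(\tau\) from the span of its predecessors. The Gram--Schmidt process would give \(k+1\) orthonormal linear combinations of them with coefficients \(O(\tau^{-k-1})\). By~\eqref{eq:cov}, we would have \(\Tr\Sigma \geq k+1-O(L^{-1/2})\), contrary to~\eqref{eq:trace} for large \(L\).

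Rescale by \(1/L\), so that \(Y_0\) has radius at most \(1\) and measure \(M = \omega+O(1/L)\). Projection onto our subspace gives a continuous map \(\phi : Y_0 \to \bR^k\) with \(\phi(o)=0\) that changes distances by \(O(\tau)\). Its image is covered by \(O(\tau^{-k})\) sets of diameter \(\tau\), whose preimages have measure \(O(\tau^p)\) by (a). Thus \(M = O(\tau^{p-k})\), which forces \(p=k\) for large \(L\).

Finally, we show that the image is almost dense. Let \(s \coloneqq \tau^{1/2}\), let \(\chi \coloneqq (\omega s^p)^{-1}1_{B(0,s)}\) on \(\bR^p\), and let \(f \coloneqq \chi \ast \nu_0\), where \(\nu_0 \coloneqq \phi_\ast(\mu|_{Y_0})\). By (a), a ball of radius \(\rho \leq 2s\) centred on \(\phi(Y_0)\) has \(\nu_0\)-measure at most \(\omega\rho^p+O(s^{p+1})\). The function \(\chi \ast \chi\) is radial and non-increasing, with integral \(1\), maximum \((\omega s^p)^{-1}\), and support in \(B(0,2s)\). Writing it as a superposition of indicator functions of balls, we find that
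\[
	\int f^2 = \iint (\chi\ast\chi)(a-b)\dif\nu_0(a)\dif\nu_0(b) \leq (1+O(s))M.
\]
Since \(f\) has integral \(M\) and is supported in a ball \(B\) about \(0\) of radius \(1+O(s)\), it follows that \(\int_B(f-1)^2 = O(s)\). But \(f\) vanishes at distance more than \(s\) from \(\phi(Y_0)\). Hence, every point of the unit ball lies within \(O(s^{1/p})\) of \(\phi(Y_0)\).
\end{proof}

\subsection{From charts to Riemannian metrics}

A \(\delta\)-chart at \((x,r)\) puts \(B(x,r)\) within Gromov--Hausdorff distance \(O(\delta r)\) of a Euclidean ball. We may therefore state the intrinsic Reifenberg theorem as follows.

\begin{theorem}[{Cheeger--Colding~\cite[Theorem A.1.2]{CC}}]\label{thm:CC}
For each integer \(p \geq 1\), there is \(\delta(p)>0\) such that a compact connected metric space with \(\delta(p)\)-charts at \((x,r)\), for all \(x\) and all \(r\) below a fixed radius, is bi-H\"older homeomorphic to a closed smooth Riemannian \(p\)-manifold.
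\end{theorem}

When the errors decay like a power, the metric itself is Riemannian.

\begin{proposition}\label{prop:holder}
Let \(0<\beta<1\), and let \((X,d)\) be a compact length space with a \(Kr^\beta\)-chart \(\phi_{x,r}\) at \((x,r)\) for all \(x\) and all small \(r\). Then \(X\) has a \(C^{1,\beta}\) atlas in which \(d\) is the distance of a \(\beta\)-H\"older Riemannian metric and every isometry is of class \(C^{1,\beta}\).
\end{proposition}

\begin{proof}
We shall repeatedly change charts by the following remark. If \(B(x',r') \subset B(x,r)\), where \(r' \leq r\) and \(r^{1+\beta}/r'\) is small, then
\begin{equation}\label{eq:change}
	\phi_{x,r} = E \circ \phi_{x',r'}+O(r^{1+\beta}) \quad \text{on } B(x',r')
\end{equation}
for a Euclidean isometry \(E\), with a constant depending only on \(K\) and \(p\). Indeed, by polarisation, inner products based at \(x'\) agree in the two charts up to \(O(r'r^{1+\beta})\), and it suffices to test against \(p\) points whose images under \(\phi_{x',r'}\) approximate \(r'\) times the standard basis.

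Call an \(\bR^p\)-valued map \(f\) \emph{\((a,b)\)-flat} at \((x,r)\) if \(\abs{f-A \circ \phi_{x,r}} \leq ar\) on \(B(x,r)\) for an affine map \(A\) whose linear part lies within \(b\) of the orthogonal group. Suppose that this holds, with \(a,b \leq 1\), for all \(x \in B(x_0,\rho)\). We shall modify \(f\) so that it becomes flatter at a smaller scale.

Choose a maximal \(r/10\)-separated set \(\{x_i\}_{i \geq 1}\) and a smooth function \(0 \leq \chi \leq 1\) equal to \(1\) on \([0,1]\) and to \(0\) on \([2,\infty)\). Let \(\{\zeta_i\}\) be the partition of unity obtained by normalising the functions \(\chi(10\,d(\cdot,x_i)/r)\). With \(A_i\) the affine map at \((x_i,r)\), put
\[
	f' \coloneqq \sum\nolimits_i \zeta_i \cdot (A_i \circ \phi_{x_i,r}) \quad \text{on } B(x_0,\rho-r/5),
\]
so that \(\abs{f'-f} \leq ar\).

Fix \(x \in B(x_0,\rho-r)\), with chart \(\phi \coloneqq \phi_{x,r}\) and affine map \(A\). On \(B(x,r/10)\), only the \(O(1)\) indices with \(d(x,x_i) \leq 3r/10\) contribute. For these, \eqref{eq:change} gives affine maps \(A_i'\) with \(A_i \circ \phi_{x_i,r} = A_i' \circ \phi+O(r^{1+\beta})\) on \(B(x,r/2)\). Since both \(A_i' \circ \phi\) and \(A \circ \phi\) approximate \(f\) there, \(A_i'-A\) is \(O((a+r^\beta)r)\) on \(B(0,r)\). Let \(\tilde\zeta_i\) be obtained by normalising the functions \(\chi(10\abs{\,\cdot-\phi(x_i)}/r)\) on \(B(0,r/20)\), where their sum is at least \(1/2\). The \(j\)th derivatives of \(\tilde\zeta_i\) are \(O(r^{-j})\), and \(\zeta_i = \tilde\zeta_i \circ \phi+O(r^\beta)\) on \(B(x,r/40)\). On this last ball, therefore,
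\[
	f' = h \circ \phi+O(r^{1+\beta}), \qquad h \coloneqq A+\sum\nolimits_i \tilde\zeta_i \cdot (A_i'-A),
\]
where \(\abs{\nabla h-\nabla A}+r\abs{\nabla^2h} = O(a+r^\beta)\). Let \(\kappa \leq 1/40\), and let \(r\) be small in terms of \(\kappa\). By Taylor's theorem and~\eqref{eq:change}, \(f'\) is \((a',b')\)-flat at \((x,\kappa r)\), where
\[
	a' = C_1\kappa a+C_1\kappa^{-1}r^\beta, \qquad b' = b+C_1(a+r^\beta),
\]
and \(C_1\) depends only on \(K\) and \(p\).

Fix \(\kappa\) with \(C_1\kappa \leq \kappa^\beta/2\), and let \(r_k \coloneqq \kappa^kr_0\) for small \(r_0\). The map \(f_0 \coloneqq \phi_{x_0,10r_0}\) is \((O(r_0^\beta),0)\)-flat at \((x,r_0)\) for \(x \in B(x_0,5r_0)\). Iterating our construction, we obtain maps \(f_k\) that are \((O(r_k^\beta),O(r_0^\beta))\)-flat at \((x,r_k)\) for \(x \in B(x_0,3r_0)\), and that converge there to a map \(f\) with \(f-f_k = O(r_k^{1+\beta})\). Thus \(f\) is \((O(r^\beta),1/2)\)-flat at \((x,r)\) for all \(x \in B(x_0,r_0)\) and \(r \leq r_0\). If \(L_{x,r}\) denotes the linear part of the corresponding affine map, then
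\begin{equation}\label{eq:norms}
	d(y,z) = \abs{L_{x,r}^{-1}(f(y)-f(z))}+O(r^{1+\beta}), \qquad y,z \in B(x,r).
\end{equation}

Taking \(x=y\) and \(r=d(y,z)\), we see that \(f\) is bi-Lipschitz near \(x_0\). If \(\abs{q-f(x)} \leq r/2\), then flatness gives \(x' \in B(x,r)\) with \(\abs{q-f(x')} \leq r/4\). By iteration, \(f(B(x,2r)) \supset B(f(x),r/2)\) for \(x\) near \(x_0\) and small \(r\), so that \(f\) is a coordinate system near \(x_0\). By~\eqref{eq:norms}, the quadratic forms \(\abs{L_{x,r}^{-1}\,\cdot\,}^2\) and \(\abs{L_{x',r'}^{-1}\,\cdot\,}^2\) differ by \(O(r^\beta)\) when \(B(x',r') \subset B(x,r)\) and \(r/4 \leq r' \leq r\). Hence, they converge as \(r \to 0\) to a \(\beta\)-H\"older field \(g_x\), and
\[
	d(x,y) = \bigl(1+O(d(x,y)^\beta)\bigr)\abs{f(x)-f(y)}_{g_x}.
\]

By Campanato's criterion, a function is locally \(C^{1,\beta}\) in the coordinates \(f\) if and only if it is locally uniformly within \(O(r^{1+\beta})\) of an affine function of \(f\) on each ball \(B(x,r)\). By flatness, we may replace \(f\) here by \(\phi_{x,r}\), and by~\eqref{eq:change}, the resulting condition depends only on \(d\). Thus, coordinate changes and isometries are \(C^{1,\beta}\). Finally, \(d\) and \(g\) assign the same length to every Lipschitz curve, and \(d\) is a length metric.
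\end{proof}

\section{The extremality of Weyl's constant}\label{sec:extremal}

A finite Hausdorff measure \(\mu = \cH^p\) on a metric space satisfies
\begin{equation}\label{eq:density}
	\limsup_{r \to 0}\frac{\mu(B(x,r))}{\omega r^p} \leq 1 \quad \text{for \(\mu\)-almost every } x
\end{equation}
by~\cite[2.10.19]{Fe}. Theorem~\ref{thm:B} is therefore a consequence of Lemma~\ref{lem:order} and the following result.

\begin{theorem}\label{thm:extremal}
Let \(\Lambda\) have unit speed and counting function \(N\), and let \(\mu\) satisfy~\eqref{eq:density}. Then \(\limsup \lambda^{-p}N(\lambda) \geq mw\mu(X)\).

Suppose that \(N(\lambda) \sim mw\mu(X)\lambda^p\). Then \(p\) is an integer. Moreover, for every \(\epsilon>0\) and all small \(r\), every point \(o\) outside a set of measure at most \(\epsilon\) belongs to a Borel set \(Y\) that has an \(\epsilon\)-chart at \((o,r)\) and satisfies \(\mu(Y \cap B(o,r)) \geq (1-\epsilon)\mu(B(o,r))\).
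\end{theorem}

\begin{proof}
We may assume that \(N(\lambda) = O(\lambda^p)\). Let \(\eta>0\) be small. By Egorov's theorem, there are a compact set \(E\) with \(\mu(X \setminus E) \leq \eta\) and a radius \(R\) such that \(\mu(B(x,r)) \leq (1+\eta)\omega r^p\) for \(x \in E\) and \(r \leq R\). Let \(T_r\) be the operator on \(H\) whose kernel is the identity matrix on \(\{(x,y) \in E^2 : d(x,y) \leq r\}\) and zero elsewhere. On the one hand,
\begin{equation}\label{eq:T1}
	\norm{T_r}_{\HS}^2 = m\int_E \mu(E \cap B(x,r))\dif\mu(x) \leq (1+\eta)\,m\mu(E)\,\omega r^p.
\end{equation}
On the other hand, the kernel of \(F(r\Lambda)\) is supported in \(\{d \leq r\}\), and \(F(r\Lambda) \to 1\) strongly as \(r \to 0\). Hence, for an orthonormal basis \(v_1,\dotsc,v_m\) of \(\bC^m\),
\begin{equation}\label{eq:T2}
	\ip{T_r}{F(r\Lambda)}_{\HS} = \sum\nolimits_i \ip{1_Ev_i}{F(r\Lambda)1_Ev_i} = m\mu(E)+o(1).
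\end{equation}
Since \(\eta\) is arbitrary, the Cauchy--Schwarz inequality gives
\[
	\liminf_{r \to 0}\, \omega r^p\Tr F(r\Lambda)^2 \geq m\mu(X).
\]
By (F2) and (F3), \(\int_\rho^1 \omega r^{p-1}F(r\lambda)^2\dif r \leq \lambda^{-p}\min\{1/(pw),C/(\rho\lambda)\}\). When we sum this over the eigenvalues, those outside \([1,1/\rho]\) contribute \(O(1)\), so that
\begin{equation}\label{eq:log}
	\sum_{1 \leq \lambda_j \leq 1/\rho}\lambda_j^{-p} \geq \bigl(mw\mu(X)-o(1)\bigr)\,p\log(1/\rho), \qquad \rho \to 0.
\end{equation}
The first claim follows by partial summation.

Now suppose that \(N(\lambda) \sim mw\mu(X)\lambda^p\). Then \(\omega r^p\Tr F(r\Lambda)^2 \to m\mu(X)\) by (F3) and~\eqref{eq:tail}, so that the Cauchy--Schwarz inequality is almost an equality. Precisely, after shrinking \(R\), we obtain from \eqref{eq:T1} and~\eqref{eq:T2} that, for \(r \leq R\),
\begin{equation}\label{eq:almost}
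	\norm{\omega r^pF(r\Lambda)-T_r}_{\HS}^2 \leq C\eta r^p, \qquad \int_E \abs[\big]{\mu(E \cap B(x,r))-\omega r^p}\dif\mu(x) \leq C\eta r^p,
\end{equation}
where \(C\) is independent of \(\eta\).

Form \(k_t\) and \(I_t\) on the space \((E,d,\mu|_E)\), and let \(K_t \coloneqq \int_0^R T_r\abs{\gamma_t'(r)}\dif r\), which has kernel \(k_t\) and norm at most \(2\). By (F4) and~\eqref{eq:almost}, \(\norm{e^{-t\Lambda^2}-K_t}_{\HS} \leq C\eta^{1/2}t^{-p/4}\) for small \(t\). The semigroup law gives the same bound for \(K_t^2-K_{2t}\), that is,
\begin{equation}\label{eq:semigroup}
	\iint_{E^2}\abs{I_t-k_{2t}}^2\dif\mu\dif\mu \leq C\eta t^{-p/2}.
\end{equation}

Fix a large \(L\), then a small \(s>0\), then a small \(\eta\), and finally rescale \(E\) by a small \(\ell\). In the rescaled space, let \(E'\) be the set of \(x\) such that \(\abs{\mu(B(x,r))-\omega r^p} \leq \omega s^p/2\) whenever \(r \leq L\) is a positive multiple of \(s\). By~\eqref{eq:almost}, the proportion of \(E\) outside \(E'\) is \(O_{L,s}(\eta)\). By~\eqref{eq:semigroup}, Fubini's theorem, and the upper volume bound, the quantity
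\[
	\mu(B(o,L) \setminus E')+\sum_{t \in \{1,L^7\}}\iint_{B(o,L+1)^2}\abs{I_t-k_{2t}}^2\dif\mu\dif\mu
\]
has mean \(O_{L,s}(\eta)\) over \(o \in E\). Hence, for all \(o\) outside a proportion \(O_{L,s}(\eta^{1/2})\) of \(E\), this quantity is at most \(\eta^{1/2}\) and \(o \in E'\).

For such \(o\), let \(Y \coloneqq E' \cap B(o,L)\). Conditions (a) and (b) of Proposition~\ref{prop:flat} hold if \(s\) and \(\eta\) are small enough. If \(y,y' \in Y\), then averaging the Lipschitz function \(I_t-k_{2t}\) over \(B(y,s) \times B(y',s)\) bounds its value at \((y,y')\) by \(C(s+\eta^{1/4}s^{-p})\). Since \(k_{2t}-\gamma_{2t} \circ d \to 0\) uniformly as \(\ell \to 0\), condition (c) holds as well. Thus \(p\) is an integer, and the remaining claim follows with \(r = \ell/L\).
\end{proof}

\begin{remark}
When \(N(\lambda) = O(\lambda^p)\), inequality~\eqref{eq:log} shows that every Dixmier trace of \((1+\Lambda^2)^{-p/2}\) is at least \(mw\mu(X)\). In the setting of Theorem~\ref{thm:B}, the noncommutative volume thus dominates the Hausdorff volume, with equality for Riemannian manifolds.
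\end{remark}

\section{Spectral triples satisfying the local Weyl law}\label{sec:recon}

\subsection{A reconstruction theorem}

Before proving Theorem~\ref{thm:main}, we illustrate its hypotheses.

\begin{example}\label{ex:smooth}
Let \(D\) be a self-adjoint Dirac-type operator on a Hermitian vector bundle \(S\) over a closed connected smooth Riemannian \(p\)-manifold \(X\). Then \(d\) is the geodesic distance and \(\vol B(x,r) = (1+O(r^2))\omega r^p\). Since \(D^2\) has scalar principal symbol, \(e_\lambda(x) = w\lambda^p+O(\lambda^{p-1})\) uniformly in \(x\)~\cite{Ho,Iv}. Thus, \((C^\infty(X),L^2(X,S),D)\) is Weyl.
\end{example}

\begin{example}
Let \(D = D_1 \oplus D_2\), where \(D_1\) and \(D_2\) are Dirac operators for two distinct constant metrics on \(\bT^2\) with the same area form \(\mu\). Then (W) holds with a power remainder. However, \(d\) is the flat Finsler metric whose unit ball is the convex hull of the two unit ellipses, so that (V) fails by a constant factor, which can be made arbitrarily close to \(1\). Hence, a fixed \(\epsilon>0\) does not force a Riemannian metric.
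\end{example}

\begin{example}
The Hodge--de Rham operator on the invariant forms of a flat torus defines a first-order triple over the orbifold \(\bT^p/\{\pm1\}\). It satisfies (V) and the global Weyl law, but for \(p \geq 3\), the orbifold is not a topological manifold. Hence, the global law cannot replace (W).
\end{example}

Since a \(C^1\) manifold has a compatible smooth structure, Theorem~\ref{thm:main} and Example~\ref{ex:smooth} give a spectral criterion for smoothability, valid in every dimension.

\begin{corollary}
A compact connected Hausdorff space is homeomorphic to a closed smooth manifold of positive dimension if and only if it is the spectrum of a Weyl first-order triple.
\end{corollary}

\subsection{The proof of Theorem~\ref{thm:main}}

Until \S\ref{ssec:clifford}, we only assume that \(\Lambda\) is an \((\epsilon,R)\)-Weyl operator of unit speed on a compact length space; by Lemma~\ref{lem:order}, this covers \(\Lambda = \abs{D}\). We take \(\epsilon\) to be small in terms of \(p\) and \(m\), and through \S\ref{ssec:gauss}, the constants \(C,c>0\) depend only on \(p\) and \(m\). Inner products are linear in the second variable.

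\subsubsection{Equality in the Cauchy--Schwarz inequality}

Define operators \(\bC^m \to H\) by
\begin{gather*}
	F_r(x)v \coloneqq \sum\nolimits_j F(r\lambda_j)\ip{\psi_j(x)}{v}\psi_j, \qquad G_t(x)v \coloneqq \sum\nolimits_j e^{-t\lambda_j^2}\ip{\psi_j(x)}{v}\psi_j,\\
	u(x)v \coloneqq (wR^{-p})^{-1/2}\sum_{\lambda_j \leq 1/R}\ip{\psi_j(x)}{v}\psi_j.
\end{gather*}
They are defined wherever the pointwise form of (W) holds, and there \(F_r(x)\) is continuous in \(r>0\). For almost every \(x\), the operator \(F_r(x)\) is the column at \(x\) of the kernel of \(F(r\Lambda)\). By considering rational \(r\), we find a conull, hence dense, Borel set \(X_0\) on which the pointwise form of (W) holds and \(F_r(x)v\) is supported in \(B(x,r)\) for all \(r\) and \(v\).

For \(x,z \in X_0\), put
\[
	U(z,x) \coloneqq u(z)^\ast u(x) \in M_m(\bC), \qquad Q(x) \coloneqq u(x)u(x)^\ast.
\]
By (W), \(1-\epsilon \leq U(x,x) \leq 1+\epsilon\), whence \(\norm{U(z,x)} \leq 1+\epsilon\) and \(Q(x)u(x) = u(x)+O(\epsilon)\). The next lemma says that \(U\) behaves like parallel transport and that \(F(r\Lambda)\) is almost the average over balls.

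\begin{lemma}\label{lem:rows}
Let \(x \in X_0\), let \(v\) be a unit vector, let \(r \leq R\), and put \(\eta(r) \coloneqq \epsilon^{1/2}+(r/R)^2\). Then
\begin{gather}
	\norm[\big]{\omega r^pF_r(x)v-1_{B(x,r)}U(\cdot,x)v}^2 \leq C\eta(r)r^p,\label{eq:row}\\
	\int_{B(x,r)}\bigl((1+\epsilon)^2-\abs{U(z,x)v}^2\bigr)\dif\mu(z) \leq C\eta(r)r^p,\label{eq:deficit}\\
	\int_{B(x,r)}\norm{Q(z)-Q(x)}^2\dif\mu(z) \leq C\eta(r)r^p.\label{eq:Q}
\end{gather}
Moreover, \(\mu(B(x,r)) \geq (1-C\eta(r))\omega r^p\) for every \(x \in X\).
\end{lemma}

\begin{proof}
Let \(n(\lambda) \coloneqq \ip{v}{e_\lambda(x)v}\), so that \(\norm{F_r(x)v}^2 = \int F(r\lambda)^2\dif n(\lambda)\). We compare \(n(\lambda)\) with \(w\lambda^p\). By~\eqref{eq:tail}, the range \(\lambda>1/(\epsilon r)\) contributes \(O(\epsilon r^{-p})\) for both. On the remaining range, we integrate by parts. On \([0,1/R]\), the difference \(n(\lambda)-w\lambda^p\) is \(O(R^{-p})\), whilst \(F(r\lambda)^2\) has variation \(O(r^2/R^2)\). By (W) and (F2), the interval \([1/R,1/(\epsilon r)]\) contributes \(O(\epsilon\log(1/\epsilon)r^{-p})\).

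Now let \(a \coloneqq \omega r^pF_r(x)v\) and \(b \coloneqq 1_{B(x,r)}U(\cdot,x)v\). By the above and (F3), and by (V), respectively,
\[
	\norm{a}^2 \leq (1+C\eta(r))\omega r^p, \qquad \norm{b}^2 \leq (1+\epsilon)^2\mu(B(x,r)) \leq (1+\epsilon)^3\omega r^p.
\]
Since \(a\) is supported in \(B(x,r)\), we have, by (F1),
\[
	\ip{a}{b} = \frac{\omega r^p}{wR^{-p}}\sum_{\lambda_j \leq 1/R}F(r\lambda_j)\abs{\ip{\psi_j(x)}{v}}^2 \geq (1-C\eta(r))\omega r^p.
\]
This proves~\eqref{eq:row}, and the Cauchy--Schwarz inequality gives \(\norm{b}^2 \geq (1-C\eta(r))\omega r^p\). The latter yields~\eqref{eq:deficit} and the lower volume bound, which extends to \(X\) by density. Finally, \eqref{eq:Q} follows from~\eqref{eq:deficit}, because
\[
	\norm{Q(z)-Q(x)}_{\HS}^2 \leq 2m(1+\epsilon)^2-2\norm{U(z,x)}_{\HS}^2. \qedhere
\]
\end{proof}

\subsubsection{The Gaussian identity}\label{ssec:gauss}

We now convert the semigroup law into a statement about \((X,d,\mu)\) alone.

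\begin{lemma}\label{lem:gauss}
For all \(x,y \in X\) and \(t \leq (\epsilon R)^2\),
\[
	\abs{I_t(x,y)-\gamma_{2t}(d(x,y))} \leq C\epsilon^ct^{-p/2}.
\]
\end{lemma}

\begin{proof}
By continuity, we may take \(x \in X_0\). By (F4), \(G_t(x) = \int_0^\infty \omega r^pF_r(x)\abs{\gamma_t'(r)}\dif r\). We use~\eqref{eq:row} for \(r \leq R\), and for \(r>R\), the bound \(\norm{F_r(x)} \leq CR^{-p/2}\) given by (W) and (F2). For unit \(v\) and \(t \leq 2(\epsilon R)^2\), the result is
\begin{equation}\label{eq:heatrow}
	\norm[\big]{G_t(x)v-k_t(\cdot,x)U(\cdot,x)v} \leq C\epsilon^{1/4}t^{-p/4}.
\end{equation}
Hence, for \(y \in X_0\),
\begin{align}
	G_t(y)^\ast G_t(x) &= \int k_t(z,y)k_t(z,x)\,u(y)^\ast Q(z)u(x)\dif\mu(z)+O(\epsilon^{1/4}t^{-p/2})\notag\\
	&= I_t(x,y)U(y,x)+O(\epsilon^{1/4}t^{-p/2}),\label{eq:heat}
\end{align}
where we have used~\eqref{eq:Q} to replace \(Q(z)\) by \(Q(x)\). But \(G_t(y)^\ast G_t(x)v = (G_{2t}(x)v)(y)\) for almost every \(y\). Let \(h(y) \coloneqq I_t(x,y)-k_{2t}(x,y)\). Comparing~\eqref{eq:heat} with~\eqref{eq:heatrow} at time \(2t\), we find that, on any ball \(B\) of radius at most \(\sqrt t\),
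\begin{equation}\label{eq:L2}
	\int_B\abs{h(y)}^2\abs{U(y,x)v}^2\dif\mu(y) \leq C\epsilon^{1/2}t^{-p/2}.
\end{equation}

Let \(M \coloneqq \epsilon^{-1/(8p+8)}\) and \(s \coloneqq \sqrt t/M\). Suppose first that \(d(x,y) \leq M\sqrt t\). The integrand of~\eqref{eq:deficit} is non-negative, and at radius \(2M\sqrt t\), its integral is at most \(C\epsilon^{1/2}M^{2p}s^p \leq C\epsilon^{1/4}s^p\). By the lower volume bound, it follows that \(\int_{B(y,s)}\abs{U(\cdot,x)v}^2\dif\mu \geq \omega s^p/2\). Since \(h\) is \(Ct^{-(p+1)/2}\)-Lipschitz, \eqref{eq:L2} gives
\[
	\abs{h(y)} \leq C\bigl(M^{-1}+\epsilon^{1/4}M^{p/2}\bigr)t^{-p/2} \leq C\epsilon^ct^{-p/2}.
\]
If \(d(x,y)>M\sqrt t\), then \(I_t(x,y)\) and \(k_{2t}(x,y)\) are both \(O(e^{-M^2/16}t^{-p/2})\). Finally, \(\abs{k_{2t}-\gamma_{2t} \circ d} \leq \gamma_{2t}(R) \leq C\epsilon t^{-p/2}\).
\end{proof}

\subsubsection{The manifold}\label{ssec:manifold}

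Let \(o \in X\) and \(r \leq \epsilon^2R\). Put \(L \coloneqq \epsilon^{-\kappa}\), where \(\kappa>0\) is small in terms of \(p\) and \(m\), and rescale by \(Lr\). By (V) and Lemmas~\ref{lem:rows} and~\ref{lem:gauss}, the hypotheses of Proposition~\ref{prop:flat} hold with \(Y = B(o,L)\). Hence, \(p\) is an integer and \(X\) has a \(C\epsilon^c\)-chart at \((o,r)\), where \(C\) and \(c\) depend only on \(p\) and \(m\). Theorem~\ref{thm:CC} now proves part (1).

From now on, let \(\Lambda\) be Weyl, and allow constants to depend on the data. Given small \(r\), we define \(R\) and \(\epsilon\) by
\begin{equation}\label{eq:scales}
	\epsilon = C_0R^\alpha, \qquad r = \epsilon^2R,
\end{equation}
so that \(\epsilon\) is a constant times a positive power of \(r\). By Proposition~\ref{prop:holder}, \(X\) is a closed \(C^{1,\beta}\) manifold and \(d\) is the distance of a \(\beta\)-H\"older metric \(g\). Both \(\mu\) and \(\vol_g\) give every ball of radius \(r\) the measure \((1+o(1))\omega r^p\), uniformly. For \(f \in C(X)\), evaluating \((\omega r^p)^{-1}\iint_{d \leq r}f(x)\dif\mu(x)\dif\vol_g(y)\) in both orders and letting \(r \to 0\) shows that \(\mu = \vol_g\).

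\subsubsection{The vector bundle}

Write \(\Av_{x,s}\xi \coloneqq (\omega s^p)^{-1}\int_{B(x,s)}\xi\dif\mu\). For \(\xi \in H\), we have \((F(s\Lambda)\xi)(x) = F_s(x)^\ast\xi\) almost everywhere. If \(\xi\) is bounded, \(x \in X_0\), and \(s \leq \epsilon R\), then~\eqref{eq:row} gives
\begin{equation}\label{eq:average}
	F_s(x)^\ast\xi = u(x)^\ast\Av_{x,s}(u\xi)+O\Bigl(\epsilon^{1/4}\sup_{B(x,s)}\abs{\xi}\Bigr),
\end{equation}
where \(u\xi\) is the \(H\)-valued function \(z \mapsto u(z)\xi(z)\).

Let \(\psi\) be a finite linear combination of the \(\psi_j\); it is bounded on \(X_0\) by (W). Take \(s \coloneqq \epsilon R\), so that \(F_s(x)^\ast\psi = \psi(x)+O(s^2)\). By \eqref{eq:average} and~\eqref{eq:Q},
\[
	u(x)\psi(x) = Q(x)\Av_{x,s}(u\psi)+O(\epsilon^{1/4}) = \Av_{x,s}(u\psi)+O(\epsilon^{1/4}).
\]
If \(d(x,y) \leq r = \epsilon s\), then the volume bounds show that the symmetric difference of \(B(x,s)\) and \(B(y,s)\) has measure \(O(\epsilon^{1/2}s^p)\). Hence,
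\begin{equation}\label{eq:continuity}
	u(y)\psi(y) = u(x)\psi(x)+O(\epsilon^{1/4}), \qquad x,y \in X_0,\quad d(x,y) \leq r.
\end{equation}
Since \(u(x)^\ast u(x) = 1+O(\epsilon)\), it follows from~\eqref{eq:scales} that every function \(\ip{\psi_i(x)}{\psi_j(x)}\) is H\"older on \(X_0\), with a common exponent, and so extends to \(X\).

Fix \(\lambda\) so large that \(e_\lambda \geq 1\) on \(X_0\). Let \(V\) be the span of the \(\psi_j\) with \(\lambda_j \leq \lambda\), and let \(\ev_x : V \to \bC^m\) be evaluation at \(x \in X_0\). The Gram matrix \(T(x) \coloneqq \ev_x^\ast\ev_x\) extends to a H\"older function on \(X\) with \(m\) eigenvalues at least \(1\) and all others zero. Its ranges, therefore, form a H\"older subbundle \(S \subset X \times V\) of rank \(m\). The unitaries \(T(x)^{-1/2}\ev_x^\ast : \bC^m \to S_x\), where the inverse is taken on \(S_x\), identify \(H\) with \(L^2(X,S)\). They send \(\psi\) to the H\"older section
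\[
	x \mapsto T(x)^{-1/2}\sum_{\lambda_j \leq \lambda}\ip{\psi_j(x)}{\psi(x)}\psi_j,
\]
and the elements of \(V\) span every fibre.

\subsubsection{The Clifford action}\label{ssec:clifford}

Combining \eqref{eq:average} and~\eqref{eq:continuity}, we obtain, for every bounded Borel function \(h\),
\begin{equation}\label{eq:scalar}
	F_r(x)^\ast(h\psi) = (\Av_{x,r}h)\,\psi(x)+O\Bigl(r^c\sup_{B(x,r)}\abs{h}\Bigr).
\end{equation}
Let \(f\) be a real Lipschitz function, and take \(h \coloneqq (f-f(x))^2\). By Rademacher's theorem,
\begin{equation}\label{eq:double}
	r^{-2}\bigl[[F(r\Lambda),f],f\bigr]\psi \to (p+2)^{-1}\abs{\dif f}_g^2\,\psi, \qquad r \to 0,
\end{equation}
boundedly and almost everywhere.

Now let \(\Lambda = \abs{D}\). By (F1), \(r^{-2}\ip{\xi}{(1-F(rD))\xi'} \to \ip{D\xi}{D\xi'}/(2p+4)\) for \(\xi,\xi' \in \Dom D\). By Lemma~\ref{lem:order}, \([D,f]\) is bounded and commutes with \(f\), so that
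\[
	2\norm{Df\psi}^2-\ip{D\psi}{Df^2\psi}-\ip{Df^2\psi}{D\psi} = 2\norm{[D,f]\psi}^2.
\]
Pairing~\eqref{eq:double} with \(\psi\) thus gives \(\norm{[D,f]\psi}^2 = \ip{\psi}{\abs{\dif f}_g^2\psi}\). As \([D,f]\) is skew-adjoint and such \(\psi\) are dense, we conclude that
\begin{equation}\label{eq:clifford}
	[D,f]^2 = -\abs{\dif f}_g^2.
\end{equation}
Let \(f_1,\dotsc,f_p \in C^{1,\beta}(X)\) restrict to coordinates on an open set. Applying~\eqref{eq:clifford} to \(f-\sum_i q_if_i\) for all rational \(q_i\), we see that \([D,f] = \sum_i \partial_if\,[D,f_i]\) almost everywhere on that set. Hence, \(\cl(\dif f_i) \coloneqq [D,f_i]\) defines the required Clifford action, provided that \([D,f]\) is continuous for every real \(f \in C^{1,\beta}(X)\).

To check this, we first note that for every Schwartz function \(\phi\), the operators \(\phi(rD)\), \(0<r \leq 1\), are uniformly bounded on \(L^\infty\). Indeed, write \(\phi = \sum_{k \geq 0}\phi_k\), where the Fourier transform of \(\phi_k\) is supported in \([-2^k,2^k]\) and \(\abs{\phi_k(s)} \leq C2^{-k(p+1)}(1+\abs{s})^{-p-1}\). By (W), almost every row of the kernel of \(\phi_k(rD)\) has \(L^2\) norm \(O(2^{-k(p+1)}r^{-p/2})\). By Lemma~\ref{lem:order} and (V), its support has measure \(O((2^kr)^p)\). Its \(L^1\) norm is therefore \(O(2^{-k})\), which is summable.

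Now let \(f \in C^{1,\beta}(X)\). In coordinates, \(B(x,r)\) differs from an ellipsoid centred at \(x\) by a set of measure \(O(r^{p+\beta})\), and \(\mu\) has a \(\beta\)-H\"older density. Thus \(\Av_{x,r}(f-f(x)) = O(r^{1+\beta})\). By~\eqref{eq:scalar} with \(h \coloneqq f-f(x)\), there is \(c>0\) such that
\[
	(1-F(rD))f\psi = f\,(1-F(rD))\psi-[F(rD),f]\psi = O(r^{1+c}) \quad \text{in } L^\infty.
\]
Choose \(\chi \in C_c^\infty(\bR)\) equal to \(1\) near \(0\). By (F1), \(\phi(s) \coloneqq s(\chi(s/2)-\chi(s))/(1-F(s))\) belongs to \(C_c^\infty(\bR)\), and
\[
	D\bigl(\chi(rD/2)-\chi(rD)\bigr)f\psi = r^{-1}\phi(rD)(1-F(rD))f\psi = O(r^c) \quad \text{in } L^\infty.
\]
Hence, the continuous sections \(D\chi(2^{-k}D)f\psi\) converge uniformly to \(Df\psi\), so that \([D,f]\psi\) is continuous. Since such \(\psi\) span every fibre of \(S\), the endomorphism \([D,f]\) is continuous. This completes the proof of Theorem~\ref{thm:main}. \qed

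\section{Connes--Landi deformations and Dirichlet spaces}\label{sec:appl}

\subsection{Connes--Landi deformations}

Let \(G\) be a compact Abelian Lie group, and write \(e(t) \coloneqq e^{2\pi it}\) for \(t \in \bT = \bR/\mathbb{Z}\). Let \((\cA,H,D)\) be a spectral triple, together with a strongly continuous unitary representation \(t \mapsto U_t\) of \(G\) that commutes with \(D\). We assume that \(\cA\) is spanned by the isotypic subspaces
\[
	\cA_\bx \coloneqq \{a \in \cA : U_taU_t^\ast = e(\ip{\bx}{t})a \text{ for all } t \in G\}, \qquad \bx \in \widehat G.
\]
For a \(\bT\)-valued bicharacter \(\Theta\) on \(\widehat G\), the \emph{Connes--Landi deformation} \((\cA_\Theta,H,D)\) is defined by letting \(\cA_\Theta\) be the \(\ast\)-algebra spanned by the operators \(aU_{-\Theta(\bx,\cdot)}\) for \(a \in \cA_\bx\)~\cite{CL,Ca15}. Note that \((\cA_{-\Theta})_\Theta = \cA\).

Let \(\theta \in H^2(\widehat G,\bT)\) be the class of \(\Theta\), and put \(\iota(\bx,\by) \coloneqq \Theta(\bx,\by)-\Theta(\by,\bx)\). The order zero and order one conditions in \'Ca\'ci\'c's definition of a \(\theta\)-commutative spectral triple take the form
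\begin{equation}\label{eq:theta}
	ba = e(\iota(\bx,\by))\,ab, \qquad b[D,a] = e(\iota(\bx,\by))[D,a]b, \qquad a \in \cA_\bx,\ b \in \cA_\by.
\end{equation}

\begin{theorem}\label{thm:CL}
If \((\cA,H,D)\) satisfies~\eqref{eq:theta}, then \((\cA_{-\Theta},H,D)\) is commutative and satisfies the order one condition. Suppose that the latter triple satisfies the remaining conditions for a Weyl triple of dimension \(p\). Then \(p\) is an integer, and \((\cA,H,D)\) is the Connes--Landi deformation by \(\Theta\) of a spectral triple \((\mathcal B,L^2(X,S),D)\), where:
\begin{enumerate}
	\item \(X\) is a closed smooth \(G\)-manifold of dimension \(p\) with a continuous \(G\)-invariant Riemannian metric;
	\item \(S\) is a continuous \(G\)-equivariant Clifford module over \(X\);
	\item \(\mathcal B \subset C(X)\) is a dense algebra of Lipschitz functions, and \([D,f] = \cl(\dif f)\) for all Lipschitz \(f\).
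\end{enumerate}
\end{theorem}

\begin{proof}
For \(a \in \cA_\bx\) and \(b \in \cA_\by\), let \(\tilde a \coloneqq aU_{\Theta(\bx,\cdot)}\) and \(\tilde b \coloneqq bU_{\Theta(\by,\cdot)}\). Then
\[
	\tilde b\tilde a = e(\Theta(\by,\bx))\,ba\,U_{\Theta(\bx+\by,\cdot)} = e(\Theta(\bx,\by))\,ab\,U_{\Theta(\bx+\by,\cdot)} = \tilde a\tilde b,
\]
and the same computation applies to \([D,\tilde a] = [D,a]U_{\Theta(\bx,\cdot)}\). We may thus apply Theorem~\ref{thm:main} to \(\mathcal B \coloneqq \cA_{-\Theta}\).

Since \(G\) normalises \(\mathcal B\) and commutes with \(D\), it acts on \((X,d)\) by isometries, which preserve \(\mu = \vol_g\); the action is continuous because \(\mathcal B\) is spanned by isotypic elements. It also preserves the space \(V\) used to construct \(S \subset X \times V\), and \(T(t \cdot x) = U_tT(x)U_t^\ast\), so that \(S\) and \(\cl\) are equivariant. By Proposition~\ref{prop:holder}, \(G\) acts by \(C^1\) diffeomorphisms. A continuous action of a Lie group by \(C^1\) diffeomorphisms is a \(C^1\) action~\cite{Mo}, and a \(C^1\) action of a compact Lie group on a closed manifold is \(C^1\)-conjugate to a smooth action~\cite{Pa}.
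\end{proof}

\subsection{Dirichlet spaces}

We conclude with the scalar case, where our hypotheses are necessary as well as sufficient. By a \emph{compact Dirichlet space}, we mean a compact metrisable space \(X\) with a finite measure \(\mu\) of full support and a strongly local regular Dirichlet form \(\cE\), whose generator \(\Delta \geq 0\) has compact resolvent, and whose intrinsic distance \(d\) is finite and induces the topology. In this situation, \(d\) is a length metric~\cite{Sto} and \(\Lambda \coloneqq \Delta^{1/2}\) has unit speed~\cite{Stu,Sik}.

\begin{theorem}\label{thm:dirichlet}
Let \((X,\mu,\cE)\) be a compact Dirichlet space and let \(p>0\) be real. Then \(\Delta^{1/2}\) is Weyl of dimension \(p\) if and only if \(p\) is an integer and, for some \(\beta>0\), the space \(X\) is a closed \(C^{1,\beta}\) manifold of dimension \(p\) with a \(\beta\)-H\"older Riemannian metric \(g\), such that
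\[
	\mu = \vol_g, \qquad \Dom\cE = H^1(X), \qquad \cE(f) = \int\abs{\dif f}_g^2\dif\mu.
\]
\end{theorem}

\begin{proof}
Suppose that \(\Lambda\) is Weyl. The manifold, metric, and measure are given by \S\ref{ssec:manifold}. The constant function \(1\) is an eigenvector with eigenvalue \(0\), so that integrating~\eqref{eq:double} with \(\psi=1\) gives
\[
	2r^{-2}\ip{f}{(1-F(r\Lambda))f} \to (p+2)^{-1}\int\abs{\dif f}_g^2\dif\mu
\]
for real Lipschitz \(f\). By (F1) and Fatou's lemma, \(f \in \Dom\cE\), and then \(\cE(f) = \int\abs{\dif f}_g^2\dif\mu\). As \(\cE\) is closed, this extends to \(H^1(X)\).

Next, \eqref{eq:continuity} with \(\psi=1\) shows that \(U(y,x) = 1+O(\epsilon^{1/4})\) when \(d(x,y) \leq r\). By~\eqref{eq:heat} and Lemma~\ref{lem:gauss}, the heat kernel at time \(2r^2\) is therefore at least \(cr^{-p}\) on \(\{d \leq r\}\). Since it is non-negative elsewhere,
\[
	\cE(f) \geq \frac{\ip{f}{(1-e^{-2r^2\Delta})f}}{2r^2} \geq \frac{c}{4r^{p+2}}\iint_{d \leq r}\abs{f(x)-f(y)}^2\dif\mu\dif\mu
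\]
for all small \(r\). Thus, the local mollifications of any \(f \in \Dom\cE\) are bounded in \(H^1\), and \(f \in H^1(X)\).

Conversely, let \(g\) be \(\beta\)-H\"older. Then \(d\) is the Riemannian distance, and (V) holds with a power remainder. Fix \(x \in X\) and a large \(\lambda\), and rescale by \(1/\lambda\). We must show that \(e_1(x) = w+O(\lambda^{-c})\), uniformly in \(x\). Let \(\delta \coloneqq \lambda^{-\kappa}\) for a small \(\kappa>0\). Let \(\zeta \geq 0\) be an even Schwartz function of integral \(1\) with Fourier transform supported in \([-1,1]\), and let \(\phi_\pm\) be the convolution of \(\delta^{-2}\zeta(\delta^{-2}s)\) with the indicator function of \(\{\abs{s} \leq 1 \pm \delta\}\). Then
\[
	\phi_-(s)-C\delta(1+\abs{s})^{-p-1} \leq 1_{[-1,1]}(s) \leq \phi_+(s)+C\delta(1+\abs{s})^{-p-1}.
\]
Nash's heat kernel bound gives \(e_s(x) \leq C(1+s)^p\), so it suffices to show that the kernel of \(\phi_\pm(\Lambda)\) at \((x,x)\) is \(w+O(\lambda^{-c})\).

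By finite propagation, this value depends only on the metric in \(B(x,\delta^{-2}+1)\). We may thus replace \(X\) by \(\bR^p\) with a metric uniformly within \(\eta \coloneqq C(\delta^2\lambda)^{-\beta}\) of the Euclidean one. Identify the two \(L^2\) spaces by the square root of the density, and let \(\Lambda_0\) be the Euclidean operator. Comparison of the quadratic forms gives \((1+\Lambda^2)^{-1}-(1+\Lambda_0^2)^{-1} = O(\eta)\) in norm. As a function of \((1+s^2)^{-1} \in [0,1]\), the function \(\phi_\pm(s)\) has \(C^2\) norm \(O(\delta^{-C})\), so that
\[
	\norm{\phi_\pm(\Lambda)-\phi_\pm(\Lambda_0)} = O(\eta\delta^{-C}).
\]
For every \(k\), the function \((1+s^2)^k\phi_\pm(s)\) is bounded uniformly in \(\delta\), so that by the De Giorgi--Nash estimates, the kernels of both operators are uniformly bounded and uniformly H\"older. Testing against the indicator function of \(B(x,\delta)\), we find that their values at \((x,x)\) differ by \(O(\delta^c+\eta\delta^{-C-p})\). The Euclidean value is \(w+O(\delta)\), and so it remains only to take \(\kappa\) small enough.
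\end{proof}

\end{document}
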